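\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\bA{\mathbb A}
\def\bP{\mathbb P}
\def\bG{\mathbb G}
\def\bC{\mathbb C}
\def\bQ{\mathbb Q}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\Pic{\mathrm{Pic}}
\def\Nef{\mathrm{Nef}}
\def\Loc{\mathrm{Loc}}
\def\Free{\mathsf{Free}}

\title[$\bA^1$-connectedness of log Fano pairs]{Log Fano pairs without units are $\bA^1$-connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

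\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $0$ and let $D$ be a reduced SNC divisor such that $-(K_X+D)$ is ample. We prove that $X\setminus D$ is $\bA^1$-connected if and only if its invertible functions are constant. This answers a question of Chen, Lehmann, and Tanimoto arising from log Manin's conjecture. We also prove that the class of any free rational curve on $X$ is the class of a free $\bA^1$-curve. The proofs rest on a dimension estimate for an affine cone which partially compactifies the space of based rational curves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture predicts that a Fano variety has many rational points. Its geometric foundation is the theorem of Campana and Koll\'ar--Miyaoka--Mori that smooth Fano varieties in characteristic $0$ are rationally connected (\cite{Cam92, KMM92}). For integral points one replaces the Fano variety by a \emph{log Fano pair} $(X,D)$. In this paper this means that $X$ is a smooth projective variety, $D=D_1+\dots+D_r$ is a reduced SNC divisor, and $-(K_X+D)$ is ample. Rational curves are replaced by \emph{$\bA^1$-curves}, that is, non-constant maps $\bP^1\to X$ which send $\bA^1$ into $U=X\setminus D$.

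The literal analogue of the connectedness theorem is false. An invertible function on $U$ is constant along every $\bA^1$-curve, and the complement of two lines in $\bP^2$ already carries a non-constant one. Santens' formulation of log Manin's conjecture excludes such functions (\cite[Conjecture 6.1]{Santens}). Chen, Lehmann, and Tanimoto argued that one should instead require $U$ to be $\bA^1$-connected (\cite[Conjecture 1.3]{CLT26}). They showed that the two hypotheses agree for toric pairs and that they can differ when $-(K_X+D)$ is only big and nef. They left open whether they can differ for a log Fano pair (\cite[Example 3.6]{CLT26}).

We show that they cannot: units are the only obstruction to $\bA^1$-connectedness. We also determine which numerical classes contain free $\bA^1$-curves.

\subsection{Main results}

The following statements hold over any algebraically closed field $\mathbf k$ of characteristic $0$.

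\subsubsection*{$\bA^1$-connectedness}

Let $\kappa$ be the rank of $\mathbf k[U]^\times/\mathbf k^\times$. A basis of this group defines a morphism $a:U\to\bG_m^\kappa$, which is the quasi-Albanese map of $U$.

\begin{theo}[Theorem~\ref{theo:main} and Corollary~\ref{coro:equiv}]\label{theo:intro1}
Let $(X,D)$ be a log Fano pair. Then $a$ is dominant, and its general fiber is irreducible and $\bA^1$-connected. The following are equivalent:
\begin{enumerate}
\item $U$ is $\bA^1$-connected;
\item $(X,D)$ carries a very free $\bA^1$-curve;
\item $H^0(X,\Omega^1_X(\log D)^{\otimes m})=0$ for every $m\geq 1$;
\item $H^0(X,\Omega^1_X(\log D))=0$;
\item $\mathbf k[U]^\times=\mathbf k^\times$;
\item $D_1,\dots,D_r$ are linearly independent in $\Pic(X)_\bQ$.
\end{enumerate}
\end{theo}

No positivity is assumed for the $D_i$ or for their normal bundles. It follows that for log Fano pairs \cite[Conjecture 1.3]{CLT26} and Santens' conjecture are the same statement. The theorem also confirms, for ample $-(K_X+D)$ in characteristic $0$, the prediction of Jovinelly, Lehmann, and Riedl recalled in \cite[Section 3.2]{CLT26}.

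\subsubsection*{Curves with prescribed contact}

The counting arguments of \cite{CLT26} are based on the morphism which sends a rational curve $f$ on a toric variety to its tuple of boundary divisors $(f^*D_i)$. We describe this morphism for every log Fano pair.

\begin{theo}[Theorem~\ref{theo:flat}]\label{theo:intro2}
Let $(X,D)$ be a log Fano pair and let $\beta$ be the class of a free rational curve on $X$. Let $W_1,\dots,W_r$ be arbitrary effective divisors on $\bP^1$ with $\deg W_i=D_i\cdot\beta$. Then there is a free rational curve $f:\bP^1\to X$ of class $\beta$, not contained in $D$, with $f^*D_i=W_i$ for every $i$.
\end{theo}

More precisely, on each component of the space of curves through a fixed very general point, the morphism $f\mapsto(f^*D_i)$ is faithfully flat onto the space of tuples of divisors avoiding the marked point.

\subsubsection*{Numerical classes of $\bA^1$-curves}

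The leading term in log Manin's conjecture for $\bA^1$-curves should be a sum over the nef cone of curves. The next result shows that this cone is indeed filled by $\bA^1$-curves.

\begin{theo}[Theorem~\ref{theo:classes}]\label{theo:intro3}
Let $(X,D)$ be a log Fano pair. A numerical class contains a free $\bA^1$-curve if and only if it contains a free rational curve on $X$. If $\mathbf k[U]^\times=\mathbf k^\times$, then every rational ray in the interior of $\Nef_1(X)$ contains the class of a very free $\bA^1$-curve.
\end{theo}

All of these results are geometric. We do not prove an asymptotic formula for integral points, and we do not treat pairs with $-(K_X+D)$ merely nef.

\subsubsection*{The method of proof}

Fix a very general point $x\in U$. A curve with $f(0)=x$ is a tuple of polynomials with fixed constant terms, and so is $(f^*D_i)$. Taking the closure in the space of coefficients, we obtain an affine cone for the $\bG_m$-action $z\mapsto\lambda z$. A point of the cone is a curve which still passes through $x$, together with some base points. In particular, the main component can never fall into $D$.

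The $\bA^1$-curves lie in the fiber of $f\mapsto(f^*D_i)$ over the vertex. Every component of this fiber has at least the expected dimension. Using ampleness, we show that the tuples with base points form a subset of smaller dimension. This proves Theorem~\ref{theo:intro2}.

It also shows that every $\bA^1$-curve through $x$ is the main component of a limit of $\bA^1$-curves in any class obtained from its own by adding a free class. Hence a maximal subvariety $F$ swept out by $\bA^1$-curves through $x$ contains curves with very many different contact orders. After a second deformation, their points at infinity are dense in $D_1\cap\dots\cap D_r$. Comparing orders of vanishing then gives $\dim F\geq\dim X-\kappa$.

\subsection{History}

\subsubsection*{$\bA^1$-curves}

Keel and McKernan studied the existence of $\bA^1$-curves and $\bA^1$-connectedness on log del Pezzo surfaces in \cite{KM99}. Chen and Zhu developed the deformation theory in all dimensions (\cite{CZ19}). They proved $\bA^1$-connectedness when a boundary stratum contains sufficiently many rational curves which are positive against the boundary. Our Lemma~\ref{lemm:endpoint} is a variant of their comb constructions.

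Recently Chen and Tseng proved the log bend-and-break conjecture of \cite{KM99}, building on work of Guo and Xie (\cite{CT26a}). This implies that log Fano pairs are $\bA^1$-uniruled, and it is the closest previous result. We do not use their theorem, but in Lemma~\ref{lemm:endpoint} we borrow their device for encoding contact orders by a smooth morphism.

\subsubsection*{Klt pairs}

In the klt setting there are no units to worry about. Free curves of higher genus were constructed in \cite{JLR25, LT26}. Xu proved that the smooth locus of a klt Fano variety is rationally connected (\cite{Xu26}), and Chen and Tseng proved that klt weak Fano orbifolds are Campana rationally connected (\cite{CT26b}). Of these works we only use \cite{Xu26}, for the last assertion of Theorem~\ref{theo:intro3}.

\subsubsection*{Spaces of based curves}

For flag varieties, cones of this kind are the Zastava spaces of \cite{FM99}. The strategy of controlling the map to a space of divisors through its central fiber comes from that theory.

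\section{Preliminaries}

\noindent
{\bf Notation}: The statements in the introduction are insensitive to extensions of algebraically closed fields, so we work over $\bC$. Throughout, $(X,D)$ is a log Fano pair of dimension $n\geq 1$, and
\[
U=X\setminus D,\qquad A=-(K_X+D),\qquad \cT=T_X(-\log D).
\]
For $I\subset\{1,\dots,r\}$ we put $S_I=\bigcap_{i\in I}D_i$, with $S_\emptyset=X$, and we put $S=D_1\cap\dots\cap D_r$. We write $N_1(X)$ for the real vector space of numerical classes of $1$-cycles, and $\Nef_1(X)$ for the dual of the pseudo-effective cone of divisors. The coordinate on $\bA^1\subset\bP^1$ is $z$.

\subsection{Log Fano pairs}

For small $\epsilon>0$ the pair $(X,(1-\epsilon)D)$ is klt Fano. Thus $X$ is rationally connected by \cite{Zha06}. In particular $X$ is simply connected, $\Pic(X)$ is torsion free, and linear and numerical equivalence of divisors agree.

The following lemma is known (see \cite{Fuj14}). We include the short proof.

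\begin{lemm}\label{lemm:stratum}
The stratum $S$ is non-empty and irreducible. It is a point or a smooth Fano variety, of dimension $n-r$.
\end{lemm}

\begin{proof}
For $J\subset\{1,\dots,r\}$ we have $-\sum_{i\in J}D_i=K_X+A+\sum_{i\notin J}D_i$. By Kawamata--Viehweg vanishing this divisor has no higher cohomology. It has no sections when $J\neq\emptyset$. The Koszul complex of the $D_i$ resolves $\cO_S$, so $H^0(S,\cO_S)=H^0(X,\cO_X)=\bC$. Finally, $S$ is smooth of codimension $r$ and $-K_S=A|_S$.
\end{proof}

Taking divisors identifies $\bC[U]^\times/\bC^\times$ with the lattice
\[
\Lambda=\Big\{m\in\bZ^r \;\Big|\; \sum_i m_iD_i\sim 0\Big\}
\]
of rank $\kappa$. It is saturated in $\bZ^r$. Its orthogonal complement $V\subset\bR^r$ has dimension $r-\kappa$, and it is the image of the map $N_1(X)\to\bR^r$ given by $\beta\mapsto(D_i\cdot\beta)$.

\subsection{Free curves and $\bA^1$-curves}

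A non-constant map $f:\bP^1\to X$ is a \emph{free rational curve} if $f^*T_X$ is nef. An $\bA^1$-curve $h$ is \emph{free} (resp.\ \emph{very free}) if $h^*\cT$ is nef (resp.\ ample). Since $h^*\cT$ is a full rank subsheaf of $h^*T_X$, a free $\bA^1$-curve is a free rational curve. The variety $U$, or a closed subvariety of it, is \emph{$\bA^1$-connected} if it contains a family of $\bA^1$-curves whose two-point evaluation map is dominant.

Let $\Free\subset N_1(X)$ be the set of classes of free rational curves. For $\beta\in\Free$, the free curves of class $\beta$ cover a dense open subset $X_\beta\subset X$. The non-free curves of a given class lie in a proper closed subset (\cite[II.3]{Kol96}).

\begin{lemm}\label{lemm:free}
The set $\Free$ is closed under addition and spans $N_1(X)$. It contains a class $\beta^+$ with $D_i\cdot\beta^+>0$ for every $i$.
\end{lemm}

\begin{proof}
Two free curves through a common point can be smoothed to a free curve, which gives the first claim. Rational curves span $N_1(X)$ by \cite[IV.3.13]{Kol96}. Given a rational curve, attach many very free teeth, each passing through a very general point of $X$ (\cite[IV.3.9]{Kol96}). Some subcomb with at least one tooth can be smoothed (\cite[II.7.9]{Kol96}). A general member of the smoothing is free, because the limit contains a very general point. Thus the class of the handle lies in the span of $\Free$.

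Free classes are nef and no $D_i$ is numerically trivial. So for each $i$ some free class is positive on $D_i$, and we let $\beta^+$ be a sum of such classes.
\end{proof}

\begin{lemm}\label{lemm:albanese}
The morphism $a:U\to\bG_m^\kappa$ is dominant, and its general fiber is irreducible of dimension $n-\kappa$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lemm:free}, $V$ meets $\bR_{>0}^r$. A very general $c\in V\cap\bR^r_{>0}$ satisfies $c^\perp\cap\bZ^r=\Lambda$. Let $x_i$ be an equation of $D_i$ at the generic point of $S$, and let $v$ be the monomial valuation there with $v(x_i)=c_i$. Its residue field is $\bC(S)(x^m : m\in\Lambda)$, a purely transcendental extension of $\bC(S)$ of transcendence degree $\kappa$.

Let $a_1,\dots,a_\kappa$ be the coordinates of $a$. Up to units of the local ring at the generic point of $S$, they are the monomials $x^m$ for $m$ in a basis of $\Lambda$. Hence the residue field is $\bC(S)(\bar a_1,\dots,\bar a_\kappa)$, with the $\bar a_j$ algebraically independent over $\bC(S)$. It follows that $a$ is dominant and that $v$ is trivial on $K=\bC(a_1,\dots,a_\kappa)$. Then $v$ is also trivial on the algebraic closure $K'$ of $K$ in $\bC(X)$, so $K'$ embeds over $K$ into the residue field. But $K$ is algebraically closed in that field. Thus $K'=K$.
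\end{proof}

\section{Curves with moving contact points}\label{sec:estimate}

A limit of curves may acquire new points of contact with $D$. In this section we bound the dimension of the families which can arise in this way.

\begin{defi}
For $I\subset\{1,\dots,r\}$, let $B_I\subset S_I$ be the closure of the union of all integral rational curves $\Gamma\subset S_I$ such that $A\cdot\Gamma=1$ and $D_j\cdot\Gamma=0$ for every $j\notin I$.
\end{defi}

\begin{lemm}\label{lemm:lines}
The subset $B_I$ is nowhere dense in $S_I$.
\end{lemm}

\begin{proof}
These curves form a bounded family since $A$ is ample. By adjunction they satisfy $-K_{S_I}\cdot\Gamma=A\cdot\Gamma+\sum_{j\notin I}D_j\cdot\Gamma=1$. A general member of a family of rational curves dominating a component of $S_I$ is free, so its anticanonical degree is at least $2$.
\end{proof}

\begin{defi}
A \emph{type} $\tau$ consists of a class $\alpha\in N_1(X)$, possibly zero, an integer $\ell\geq 0$, and vectors $c_1,\dots,c_\ell,c_\infty\in\bZ_{\geq 0}^r$. Let $N_\tau$ be the reduced scheme of tuples $(g,u_1,\dots,u_\ell)$, where $g:\bP^1\to X$ has class $\alpha$, $g(0)\in U$, the $u_j\in\bA^1\setminus\{0\}$ are distinct, and
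\[
g^*D_i=\sum_{j=1}^\ell c_{j,i}[u_j]+c_{\infty,i}[\infty]\qquad\text{for every } i.
\]
Put $I_j=\{i \mid c_{j,i}>0\}$. Let $N'_\tau\subset N_\tau$ be the closed subset where $g(u_j)\in B_{I_j}$ for some $j$. We write $N_\tau(x)$ and $N'_\tau(x)$ for the subsets where $g(0)=x$.
\end{defi}

\begin{prop}\label{prop:estimate}
Fix a type $\tau$. For a general point $x\in U$ we have
\[
\dim N_\tau(x)\leq A\cdot\alpha+\ell,\qquad \dim N'_\tau(x)\leq A\cdot\alpha+\ell-1.
\]
If $\ell=0$, then $g^*\cT$ is nef for every $g\in N_\tau(x)$.
\end{prop}

\begin{proof}
Let $N\subset N_\tau$ be an irreducible closed subvariety which dominates $X$ under $g\mapsto g(0)$. Let $(g,u_1,\dots,u_\ell)$ be a general point of $N$, and put $g'=dg(\partial_z)$. We regard $g^*\cT$ as a subsheaf of $g^*T_X$.

Let $\cE$ be the sheaf of pairs $(\sigma,(\lambda_j))$ in $g^*T_X\oplus\bigoplus_j\bC_{u_j}$ such that $\sigma$ lies in $g^*\cT$ away from the $u_j$, and $\sigma+\lambda_jg'$ lies in $g^*\cT$ near $u_j$. Since $(z-u_j)g'$ lies in $g^*\cT$ near $u_j$, this is a coherent $\cO_{\bP^1}$-module. It fits in an exact sequence
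\[
0\to g^*\cT\to\cE\to\bigoplus_{j=1}^\ell\bC_{u_j}\to 0,
\]
so $\chi(\cE)=A\cdot\alpha+n+\ell$.

A tangent vector to $N$ is a pair $(\sigma,(\lambda_j))$, where $\sigma\in H^0(g^*T_X)$ and $\lambda_j$ is the variation of $u_j$. We claim that it is a section of $\cE$. Let $x_i$ be a local equation of $D_i$ at $g(u_j)$. Over $N$, the function $x_i\circ g$ is locally a unit times $(z-u_j)^{c_{j,i}}$. Taking logarithmic derivatives, we find that modulo functions regular at $u_j$,
\[
\frac{\sigma(x_i)}{x_i\circ g}\equiv\frac{-c_{j,i}\lambda_j}{z-u_j},\qquad \frac{g'(x_i)}{x_i\circ g}\equiv\frac{c_{j,i}}{z-u_j}.
\]
Thus $\sigma+\lambda_jg'$ is logarithmic at $u_j$. The point $\infty$ does not move, so $\sigma$ itself is logarithmic there. This proves the claim.

By generic smoothness the tangent space of $N$ surjects onto $T_{g(0)}X$, which is the fiber of $\cE$ at $0$. A coherent sheaf on $\bP^1$ which is generically generated by global sections has no $H^1$. Hence
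\[
\dim N\leq h^0(\cE)=A\cdot\alpha+n+\ell .
\]
Applying this to the components of $N_\tau$ gives the first inequality. When $\ell=0$ we have also shown that $\cE=g^*\cT$ is nef. So no component of the closed locus where nefness fails can dominate $X$, which gives the last assertion.

Now suppose that $N$ is a component of $N'_\tau$, say with $g(u_1)\in B_{I_1}$ on $N$. The components of $D$ through $g(u_1)$ are exactly those indexed by $I_1$. Therefore
\[
\varepsilon:\cE\to T_{g(u_1)}S_{I_1},\qquad (\sigma,(\lambda_j))\mapsto(\sigma+\lambda_1g')(u_1)
\]
is an $\cO_{\bP^1}$-linear surjection onto a skyscraper sheaf at $u_1$. On tangent vectors to $N$ it is the differential of the map $N\to S_{I_1}$ given by $g(u_1)$. By Lemma~\ref{lemm:lines} the image of this differential is a proper subspace $\Theta$. So the tangent space of $N$ lies in $H^0(\cE')$, where $\cE'=\varepsilon^{-1}(\Theta)$ satisfies $\chi(\cE')\leq\chi(\cE)-1$. As before $H^1(\cE')=0$, and the second inequality follows.
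\end{proof}

\section{The structure of the space of rational curves on a log Fano pair}\label{sec:cone}

From now on we fix a very general point $x\in U$. It has the following properties:
\begin{itemize}
\item every rational curve through $x$ is free;
\item $x\in X_\beta$ for every $\beta\in\Free$;
\item Proposition~\ref{prop:estimate} holds at $x$ for every type;
\item the fiber of $a$ through $x$ is irreducible of dimension $n-\kappa$.
\end{itemize}
In particular, every $\bA^1$-curve $h$ with $h(0)=x$ is free. We also fix an embedding $X\subset\bP^N$ with hyperplane class $L$ such that $x=[1:0:\dots:0]$.

\subsection{The cone of based curves}

Let $\beta\in\Free$, and put $d=L\cdot\beta$ and $d_i=D_i\cdot\beta\geq 0$. Let $M_\beta$ be the scheme of maps $f:\bP^1\to X$ of class $\beta$ with $f(0)=x$. It is non-empty and smooth of pure dimension
\[
-K_X\cdot\beta=A\cdot\beta+\sum_i d_i .
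\]

We identify polynomials in $z$ of degree $\leq e$ with sections of $\cO_{\bP^1}(e)$. Let $P_\beta$ be the affine space of tuples $\mathbf f=(f_0,\dots,f_N)$ of polynomials of degree $\leq d$ with $\mathbf f(0)=(1,0,\dots,0)$. Let $Q_\beta$ be the affine space of tuples $\mathbf w=(w_1,\dots,w_r)$ with $\deg w_i\leq d_i$ and $w_i(0)=1$. Thus $Q_\beta$ has dimension $\sum_i d_i$, and it parametrizes tuples of effective divisors of degrees $d_i$ on $\bP^1\setminus\{0\}$. The point $\mathbf 1=(1,\dots,1)$ corresponds to $(d_i[\infty])_i$.

A map $f\in M_\beta$ is given by a unique tuple in $P_\beta$, and $(f^*D_i)$ is a point of $Q_\beta$. This embeds $M_\beta$ in $P_\beta\times Q_\beta$.

\begin{defi}
We let $Z_\beta$ be the closure of $M_\beta$ in $P_\beta\times Q_\beta$, and we let $\Phi_\beta:Z_\beta\to Q_\beta$ be the projection. We put
\[
H_\beta=M_\beta\cap\Phi_\beta^{-1}(\mathbf 1).
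\]
This is the space of $\bA^1$-curves $h$ of class $\beta$ with $h(0)=x$.
\end{defi}

The subset $M_\beta$ is open in $Z_\beta$: it is the locus where the sections $f_0,\dots,f_N$ have no common zero on $\bP^1$. The substitution $z\mapsto\lambda z$ defines a $\bG_m$-action on $P_\beta\times Q_\beta$ with strictly positive weights. It preserves each component of $M_\beta$, and $\Phi_\beta$ is equivariant. Every orbit has the vertex $o=((1,0,\dots,0),\mathbf 1)$ in its closure.

To describe the remaining points of $Z_\beta$, let $(T,t_0)$ be a smooth pointed curve. Let $\mu:\cS\to\bP^1\times T$ be a composition of blow-ups lying over points $(u,t_0)$ with $u\neq 0$. Suppose that $\widetilde f:\cS\to X$ is a morphism whose restriction $f_t$ to the fiber over each $t\neq t_0$ belongs to $M_\beta$. Write the special fiber as $C+\sum_uE_u$, where $C\cong\bP^1$ is the strict transform of $\bP^1\times\{t_0\}$ and $E_u$ lies over $(u,t_0)$. Put
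\[
g=\widetilde f|_C,\qquad \Gamma_u=\widetilde f_*E_u .
\]
Then $g(0)=x$ and $\beta=[g]+\sum_u[\Gamma_u]$. When $\Gamma_u\neq 0$, its support is a connected union of rational curves containing $g(u)$.

\begin{lemm}\label{lemm:limit}
As $t\to t_0$, the maps $f_t$ converge in $Z_\beta$ to a point $(\varphi\,\mathbf g,\mathbf w)$. Here $\mathbf g$ is the tuple defining $g$, $\varphi(0)=1$, and
\begin{equation}\label{eq:limit}
\mathrm{div}(\varphi)=\sum_u(L\cdot\Gamma_u)[u],\qquad \mathrm{div}(w_i)=g^*D_i+\sum_u(D_i\cdot\Gamma_u)[u].
\end{equation}
Every point of $Z_\beta$ arises in this way.
\end{lemm}

\begin{proof}
Let $G$ be an effective divisor on $X$ not containing $x$. The divisor $W=\mu_*\widetilde f^*G$ contains no fiber of $\bP^1\times T\to T$, so $f_t^*G$ converges to $W_{t_0}$. Write $\widetilde f^*G=\mu^*W-\sum_uR_u$, where $R_u$ is exceptional over $(u,t_0)$. Since $R_u$ has degree $0$ on the special fiber,
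\[
G\cdot\Gamma_u=-R_u\cdot E_u=R_u\cdot C .
\]
Restricting to $C$, we obtain $W_{t_0}=g^*G+\sum_u(G\cdot\Gamma_u)[u]$. Taking $G=D_i$ gives the limit of $w_i$. Taking for $G$ the zeroth coordinate hyperplane gives the limit of the zeroth polynomial. The limits of the other polynomials follow, since $f_t(z)\to g(z)$ for general $z$.

Conversely, any point of $Z_\beta$ is the image of $t_0$ under a map $T\to Z_\beta$ sending $T\setminus\{t_0\}$ into $M_\beta$. The induced rational map $\bP^1\times T\dashrightarrow X$ is defined away from finitely many points $(u,t_0)$ with $u\neq 0$, and we resolve it by blowing up.
\end{proof}

Note that $D_i\cdot\Gamma_u$ may be negative. Thus $g$ can meet $D$ at points where no $w_i$ vanishes. The next proposition shows that this happens only on a small subset.

\begin{prop}\label{prop:boundary}
We have $\dim\big(\Phi_\beta^{-1}(\mathbf 1)\setminus M_\beta\big)<A\cdot\beta$.
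\end{prop}

\begin{proof}
Write a point of this set as $(\varphi\,\mathbf g,\mathbf 1)$, as in Lemma~\ref{lemm:limit}. Let $u_1,\dots,u_\ell$ be the zeros of $\varphi$ in $\bA^1$, and put $\alpha=[g]$. By \eqref{eq:limit}, $g^*D_i$ is supported on $\{u_1,\dots,u_\ell,\infty\}$, and its multiplicity at $u_j$ is
\[
c_{j,i}=-D_i\cdot\Gamma_{u_j}.
\]
Hence $(g,u_1,\dots,u_\ell)\in N_\tau(x)$ for some type $\tau$. Our point is determined by this tuple and by the multiplicities of the zeros of $\varphi$. There are finitely many possibilities for $\tau$ and for the classes $[\Gamma_u]$, so we may fix them. We have
\[
A\cdot\beta=A\cdot\alpha+\sum_{j=1}^\ell A\cdot\Gamma_{u_j}+A\cdot\Gamma_\infty ,
\]
where $A\cdot\Gamma_{u_j}\geq 1$ because $A$ is an ample Cartier divisor.

If $\Gamma_\infty\neq 0$ or if some $A\cdot\Gamma_{u_j}\geq 2$, then $A\cdot\alpha+\ell<A\cdot\beta$. In this case we conclude by the first inequality of Proposition~\ref{prop:estimate}.

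Otherwise $A\cdot\alpha+\ell=A\cdot\beta$, and $\ell\geq 1$ since our point is not in $M_\beta$. The cycle $\Gamma_{u_1}$ has $A$-degree $1$, so it is an integral rational curve. For $i\in I_1$ we have $D_i\cdot\Gamma_{u_1}<0$, and therefore $\Gamma_{u_1}\subset D_i$. For $i\notin I_1$ we have $D_i\cdot\Gamma_{u_1}=0$. It follows that $g(u_1)\in\Gamma_{u_1}\subset B_{I_1}$. So the tuple lies in $N'_\tau(x)$, and we conclude by the second inequality of Proposition~\ref{prop:estimate}.
\end{proof}

\subsection{The main result}

\begin{theo}\label{theo:flat}
Let $\beta\in\Free$, let $M$ be a component of $M_\beta$, and let $Z\subset Z_\beta$ be its closure. Then $\Phi_\beta:M\to Q_\beta$ is flat and surjective, of relative dimension $A\cdot\beta$. Moreover $M$ is dense in every fiber of $Z\to Q_\beta$.

In particular, $H_\beta$ is non-empty and dense in $\Phi_\beta^{-1}(\mathbf 1)$.
\end{theo}

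\begin{proof}
Since $Z$ is irreducible of dimension $A\cdot\beta+\dim Q_\beta$, every component of a fiber of $Z\to Q_\beta$ has dimension at least $A\cdot\beta$. By Proposition~\ref{prop:estimate} with $\ell=0$ we have $\dim H_\beta\leq A\cdot\beta$. Together with Proposition~\ref{prop:boundary}, this shows that the fiber of $Z$ over $\mathbf 1$, which contains $o$, has dimension exactly $A\cdot\beta$.

Let $Y\subset Z$ be closed and $\bG_m$-stable. For each $e$, the set of points of $Y$ at which the fiber of $Y\to Q_\beta$ has local dimension $\geq e$ is closed and $\bG_m$-stable. If it is non-empty then it contains $o$. So no fiber of $Y$ has larger dimension than the fiber over $\mathbf 1$. We apply this to $Y=Z$ and to $Y=Z\setminus M$. It follows that every non-empty fiber of $Z$ has pure dimension $A\cdot\beta$, and that $M$ is dense in it.

To prove surjectivity, choose $A\cdot\beta$ homogeneous functions of positive weight on $Z$ whose only common zero on the fiber over $\mathbf 1$ is $o$. Together with $\Phi_\beta$ they define a morphism $Z\to Q_\beta\times\bA^{A\cdot\beta}$. It is finite by the graded Nakayama lemma, and hence surjective by dimension. Thus every fiber of $Z\to Q_\beta$ is non-empty, and so it meets $M$. Finally, $M\to Q_\beta$ is flat because it is an equidimensional surjection of smooth varieties.
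\end{proof}

Theorem~\ref{theo:intro2} follows, since after a change of coordinate the divisors $W_i$ avoid $0$.

\begin{exam}
Let $G$ be a form of degree $e\leq n$ defining a smooth hypersurface in $\bP^n$, and let $d\geq 1$. Theorem~\ref{theo:flat} says that every non-zero binary form of degree $de$ equals $G(f_0,\dots,f_n)$ for some binary forms $f_j$ of degree $d$ without a common zero.
\end{exam}

\section{$\bA^1$-connectedness of log Fano pairs}\label{sec:connected}

For an irreducible component $H$ of some $H_\beta$, let $\Loc(H)\subset X$ be the closure of the union of the curves parametrized by $H$. It is an irreducible subvariety containing $x$. We give two ways to modify $H$ without making $\Loc(H)$ smaller.

\subsection{Changing the numerical class}

\begin{lemm}\label{lemm:grow}
Let $\beta,\beta'\in\Free$ and let $H$ be a component of $H_\beta$. Then there is a component $H'$ of $H_{\beta+\beta'}$ with $\Loc(H)\subset\Loc(H')$.
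\end{lemm}

\begin{proof}
Let $h\in H$ be given by the tuple $\mathbf h$. Since $x\in X_{\beta'}$, for general $u\in\bA^1$ there is a free rational curve $f$ of class $\beta'$ through $h(u)$. Regard $h\cup f$ as a map from the special fiber of the blow-up of $\bP^1\times\bA^1$ at $(u,0)$. Both components are free, so the pullback of $T_X$ twisted by $-[0]$ has no $H^1$. Hence, after an \'etale base change, the map extends to the nearby fibers with $0$ still mapping to $x$. By Lemma~\ref{lemm:limit}, $Z_{\beta+\beta'}$ contains the point
\[
\Big((1-z/u)^{L\cdot\beta'}\,\mathbf h,\ \big((1-z/u)^{D_i\cdot\beta'}\big)_i\Big).
\]
Letting $u\to\infty$, we find that $(\mathbf h,\mathbf 1)\in Z_{\beta+\beta'}$. Here $\mathbf h$ is viewed as a tuple of polynomials of degree $\leq L\cdot(\beta+\beta')$.

The points $(\mathbf h,\mathbf 1)$ with $h\in H$ form an irreducible subset of $\Phi_{\beta+\beta'}^{-1}(\mathbf 1)$. By Theorem~\ref{theo:flat} this subset lies in the closure of a component $H'$ of $H_{\beta+\beta'}$. Every homogeneous equation of $\Loc(H')$ vanishes identically on the tuples in $H'$. Therefore it vanishes on each $\mathbf h$.
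\end{proof}

\subsection{Moving the point at infinity}

By Lemma~\ref{lemm:stratum} and \cite{Cam92, KMM92}, $S$ is rationally connected. So every point of $S$ lies on a map $\psi:\bP^1\to S$ with $\psi^*T_S$ ample (\cite[IV.3.9]{Kol96}); when $S$ is a point we take the constant map. The maps of this kind in a given class cover an open subset of $S$. Thus finitely many classes suffice to cover $S$. We denote their images in $N_1(X)$ by $\gamma_1,\dots,\gamma_s$.

\begin{lemm}\label{lemm:endpoint}
Let $H$ be a component of $H_\beta$. Assume that $D_i\cdot\beta>0$ and $D_i\cdot(\beta+\gamma_j)>0$ for all $i$ and $j$. Then for some $j$ there is a component $H'$ of $H_{\beta+\gamma_j}$ such that $\Loc(H)\subset\Loc(H')$ and the points $h'(\infty)$ with $h'\in H'$ are dense in $S$.
\end{lemm}

\begin{proof}
Let $h\in H$. Since $D_i\cdot\beta>0$ for every $i$, we have $h(\infty)\in S$. Choose a map $\psi:\bP^1\to S$ through $h(\infty)$, of some class $\gamma_j$, with $\psi^*T_S$ ample. Put $c_i=D_i\cdot\beta$ and $e_i=D_i\cdot(\beta+\gamma_j)$.

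Let $\cS$ be the blow-up of $\bP^1\times\bA^1$ at $(\infty,0)$. Its special fiber is $\cS_0=C+E$, where $E$ is the exceptional curve, and we call the node $\nu$. Let $\Sigma_0$ and $\Sigma_\infty$ be the strict transforms of $\{0\}\times\bA^1$ and $\{\infty\}\times\bA^1$. The divisors
\[
W_i=e_i\Sigma_\infty+c_iE
\]
satisfy $W_i|_C=c_i[\nu]$ and $W_i\cdot E=e_i-c_i=D_i\cdot\gamma_j$.

Following \cite[Section 3]{CT26a}, let $\mathcal Y\to\cS\times X$ be the scheme of tuples of isomorphisms $\cO(W_i)\cong\cO(D_i)$ which match the canonical sections. Locally it is defined in $\cS\times X\times\bG_m^r$ by the equations $x_i/\theta_i=\omega_i$, where $x_i$ and $\omega_i$ are equations of $D_i$ and $W_i$, and the $\theta_i$ are the coordinates on $\bG_m^r$. Since $D$ is SNC, $\mathcal Y\to\cS$ is smooth. Its relative tangent bundle is the pullback of $\cT$.

We construct a section of $\mathcal Y$ over $\cS_0$. On $C$ we use $h$, which lifts uniquely because $h^*D_i=W_i|_C$. On $E$ we use $\psi$, parametrized so that $\psi(\nu)=h(\infty)$. The line bundles $\cO(W_i)|_E$ and $\psi^*\cO(D_i)$ have the same degree, and both canonical sections vanish identically on $E$. So any isomorphisms between them define a lift. We scale them to agree with the lift of $h$ at $\nu$.

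Let $\mathcal N\to\bA^1$ be the scheme of sections of $\mathcal Y$ over the fibers of $\cS$ which send the point on $\Sigma_0$ to $x$. Since $e_i>0$, evaluation along $\Sigma_\infty$ defines a morphism $\mathcal N\to S$. We claim that $\mathcal N\to\bA^1\times S$ is smooth at our section.

Let $\mathcal F$ be the pullback of $\cT$ to $\cS_0$. There are exact sequences
\begin{gather*}
0\to\psi^*\cT(-\nu)\to\mathcal F(-\Sigma_0)\to h^*\cT(-[0])\to 0,\\
0\to\cO_E^{\oplus r}\to\psi^*\cT\to\psi^*T_S\to 0 .
\end{gather*}
As $h^*\cT$ and $\psi^*\cT$ are nef, $H^1(\mathcal F(-\Sigma_0))=0$. So $\mathcal N$ is smooth over $\bA^1$ at our section, and its relative tangent space contains $H^0(\psi^*\cT(-\nu))$. This space surjects onto $H^0(\psi^*T_S(-\nu))$. By ampleness, the latter surjects onto the fiber of $\psi^*T_S$ at $E\cap\Sigma_\infty$. The claim follows.

Let $\mathcal N^\circ$ be an irreducible open neighborhood of our section on which $\mathcal N\to\bA^1\times S$ is smooth. Its part over $\bA^1\setminus\{0\}$ is a dense irreducible subset, and it parametrizes $\bA^1$-curves of class $\beta+\gamma_j$ through $x$. In particular $\beta+\gamma_j\in\Free$, and these curves lie in a single component $H'$ of $H_{\beta+\gamma_j}$. Their points at infinity are dense in $S$. By specialization, $\Loc(H')$ contains $h(\bP^1)$.

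There are only finitely many choices for $j$ and $H'$. So one choice works for a dense set of $h\in H$, and for that choice $\Loc(H)\subset\Loc(H')$.
\end{proof}

\subsection{The main result}

\begin{theo}\label{theo:main}
There are a class $\beta\in\Free$ and a component $H$ of $H_\beta$ such that $\Loc(H)$ is the closure of the fiber of $a:U\to\bG_m^\kappa$ through $x$. A general fiber of $a$ is $\bA^1$-connected.
\end{theo}

\begin{proof}
By Theorem~\ref{theo:flat} the spaces $H_\beta$ are non-empty. Choose $\beta$ and $H$ so that $F=\Loc(H)$ has the largest possible dimension. Since $a$ is constant on $\bA^1$-curves, $F$ lies in the closure of the fiber through $x$. That fiber is irreducible of dimension $n-\kappa$. So we suppose that $\dim F<n-\kappa$ and derive a contradiction.

Choose $J\subset\{1,\dots,r\}$ of size $r-\kappa$ such that $V$ projects isomorphically onto $\bR^J$. Then the map
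\begin{equation}\label{eq:onto}
N_1(X)\to\bR^J,\qquad \alpha\mapsto(D_i\cdot\alpha)_{i\in J}
\end{equation}
is surjective. Let $X^\circ\subset X$ be an affine open subset meeting $S$ on which each $D_i$ has an equation $x_i$. Let $y_1,\dots,y_{n-r}$ be regular functions on $X^\circ$ whose restrictions to $S$ are algebraically independent. The $y_k$ together with the $x_i$ for $i\in J$ are $n-\kappa$ functions. Hence they satisfy a non-trivial polynomial relation on $F\cap X^\circ$:
\begin{equation}\label{eq:relation}
\sum_{m\in\mathsf M}R_m(y_1,\dots,y_{n-r})\prod_{i\in J}x_i^{m_i}=0 .
\end{equation}
Here $\mathsf M\subset\bZ_{\geq 0}^J$ is finite and non-empty, and every $R_m$ is a non-zero polynomial.

We claim that there is a class $\beta'\in\Free$ such that for every $j=1,\dots,s$:
\begin{enumerate}
\item $D_i\cdot(\beta+\beta')>0$ and $D_i\cdot(\beta+\beta'+\gamma_j)>0$ for all $i$, and
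\item the integers $\sum_{i\in J}m_i\,D_i\cdot(\beta+\beta'+\gamma_j)$ for $m\in\mathsf M$ are pairwise distinct.
\end{enumerate}
Indeed, for a large integer $e$ the first condition holds on all of $e\beta^++\Free$. This set is Zariski dense in $N_1(X)$ by Lemma~\ref{lemm:free}. By the surjectivity of \eqref{eq:onto}, the second condition fails only on finitely many affine hyperplanes. This proves the claim.

Now apply Lemma~\ref{lemm:grow} and then Lemma~\ref{lemm:endpoint}. For some $j$ we obtain a component $H'$ of $H_{\beta+\beta'+\gamma_j}$ such that $F\subset\Loc(H')$ and the points at infinity are dense in $S$. By maximality, $\Loc(H')=F$.

Choose $h\in H'$ such that $h(\infty)$ lies in $S\cap X^\circ$ and none of the functions $R_m(y)$ vanishes at $h(\infty)$. The function $x_i\circ h$ vanishes at $\infty$ to order exactly $D_i\cdot(\beta+\beta'+\gamma_j)$. By (2), the terms of \eqref{eq:relation} pull back to functions with pairwise distinct finite orders of vanishing at $\infty$. So their sum is non-zero, contradicting $h(\bP^1)\subset F$. This proves the first assertion.

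Since $H$ is stable under $z\mapsto\lambda z$, the points $h(1)$ with $h\in H$ are dense in the fiber through $x$. By Lemma~\ref{lemm:albanese}, a unique component $Y$ of $U\times_{\bG_m^\kappa}U$ dominates $\bG_m^\kappa$. The $\bA^1$-curves on $U$ form countably many irreducible families, and what we have shown applies to every very general $x$. Therefore one of these families dominates $Y$ under $h\mapsto(h(0),h(1))$. Restricting it over a general point of $\bG_m^\kappa$ gives the second assertion.
\end{proof}

\begin{coro}\label{coro:equiv}
Conditions {\rm (1)--(6)} of Theorem~\ref{theo:intro1} are equivalent.
\end{coro}

\begin{proof}
Conditions (5) and (6) both say that $\kappa=0$. Theorem~\ref{theo:main} gives (5) $\Rightarrow$ (1). The converse holds because units are constant on $\bA^1$-curves.

(5) $\Rightarrow$ (2): By Theorem~\ref{theo:main} there is a component $H$ with $\Loc(H)=X$. For any such $H$, evaluation at $1$ is dominant. By generic smoothness, for general $h\in H$ the sections of $h^*\cT(-[0])$ generate the fiber at $1$. Thus $h^*\cT$ is ample.

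(2) $\Rightarrow$ (3): The deformations of a very free $\bA^1$-curve cover a dense subset of $X$. On a general one, $\Omega^1_X(\log D)^{\otimes m}$ restricts to a sum of line bundles of negative degree.

(3) $\Rightarrow$ (4) is trivial. For (4) $\Rightarrow$ (5), take the logarithmic differential of a unit.
\end{proof}

\begin{rema}
Ampleness enters the argument at two main points: it makes $S$ rationally connected, and it makes every cycle $\Gamma_u$ in Proposition~\ref{prop:boundary} lower the expected dimension. It cannot be weakened to big and nef, by \cite[Example 3.6]{CLT26}. In that example $S$ is an elliptic curve.
\end{rema}

\section{Consequences for log Manin's conjecture}\label{sec:manin}

\subsection{Numerical classes}

\begin{theo}\label{theo:classes}
Let $(X,D)$ be a log Fano pair.
\begin{enumerate}
\item The set of classes of free $\bA^1$-curves is equal to $\Free$.
\item If $\kappa=0$, there is a class $\beta_0\in\Free$ such that every class in $\beta_0+\Free$ contains a very free $\bA^1$-curve.
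\item If $\kappa=0$, every rational ray in the interior of $\Nef_1(X)$ contains the class of a very free $\bA^1$-curve.
\end{enumerate}
\end{theo}

\begin{proof}
(1) A free $\bA^1$-curve is a free rational curve. Conversely, for $\beta\in\Free$ the space $H_\beta$ is non-empty by Theorem~\ref{theo:flat}, and its members are free.

(2) Let $\beta_0$ be the class given by Theorem~\ref{theo:main}. By Lemma~\ref{lemm:grow}, for every $\beta'\in\Free$ some component $H'$ of $H_{\beta_0+\beta'}$ has $\Loc(H')=X$. As in the proof of Corollary~\ref{coro:equiv}, its general member is very free.

(3) We first check that the closed cone generated by $\Free$ is $\Nef_1(X)$. By duality it suffices to find, for each $\bQ$-divisor $G$ which is not pseudo-effective, a free rational curve of negative $G$-degree.

Since $X$ is of Fano type, by \cite{BCHM10} a $G$-minimal model program $X\dashrightarrow X'$ ends with a Mori fiber space. Its general fiber is a klt Fano variety on which the transform $G'$ of $G$ is anti-ample. By \cite[Theorem 1.1]{Xu26}, the smooth locus of a klt Fano variety contains a free rational curve. Such a curve in a general fiber is also free in the smooth locus of $X'$. The map $X'\dashrightarrow X$ is an open immersion outside a subset of codimension $\geq 2$, and a general deformation of the curve avoids this subset. It therefore lifts to a free curve on $X$ of negative $G$-degree.

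Now let $\alpha$ be a rational class in the interior of $\Nef_1(X)$. For a small rational $\epsilon>0$ the class $\alpha-\epsilon\beta_0$ is still in the interior. So it is a non-negative rational combination of elements of $\Free$. Hence a multiple of $\alpha$ lies in $\beta_0+\Free$, and we apply (2).
\end{proof}

\begin{rema}
Suppose that $\kappa=0$. By Lemma~\ref{lemm:stratum} the Clemens complex has a face containing all $r$ components of $D$. The exponent attached to this face as in \cite[Section 6]{CLT26} is $b=\mathrm{rk}\,\Pic(U)+r=\rho(X)$. By Lemma~\ref{lemm:free} and Theorem~\ref{theo:classes}, the number of classes $\beta$ with $A\cdot\beta\leq d$ which contain a very free $\bA^1$-curve has order of magnitude $d^{\rho(X)}$. In each such class the very free $\bA^1$-curves form a family of dimension $A\cdot\beta+n$. These are the numbers which Batyrev's heuristic requires in order to produce the growth rate $q^dd^{b-1}$.
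\end{rema}

\subsection{Pairs over number fields}

\begin{coro}
Let $(X,D)$ be a log Fano pair over a number field $K$. Then $\overline K[U]^\times=\overline K^\times$ if and only if $U$ is geometrically $\bA^1$-connected. In this case the reduction of $(X,D)$ modulo all but finitely many primes is geometrically separably $\bA^1$-connected.
\end{coro}

\begin{proof}
The first claim is Theorem~\ref{theo:intro1} over $\overline K$. A very free $\bA^1$-curve is defined over a finite extension of $K$. It spreads out to a very free $\bA^1$-curve modulo almost every prime, and the existence of such a curve implies separable $\bA^1$-connectedness (\cite{CZ19}).
\end{proof}

\end{document}
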